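\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{fact}[lemma]{Fact}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{prob}[lemma]{Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Omt}{\widetilde{\Omega}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\nnz}{\mathrm{nnz}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\mA}{\mathbf{A}}
\newcommand{\mB}{\mathbf{B}}
\newcommand{\mD}{\mathbf{D}}
\newcommand{\mF}{\mathbf{F}}
\newcommand{\mG}{\mathbf{G}}
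\newcommand{\mH}{\mathbf{H}}
\newcommand{\mI}{\mathbf{I}}
\newcommand{\mM}{\mathbf{M}}
\newcommand{\mP}{\mathbf{P}}
\newcommand{\mU}{\mathbf{U}}
\newcommand{\mV}{\mathbf{V}}
\newcommand{\mW}{\mathbf{W}}
\newcommand{\mZ}{\mathbf{Z}}

\begin{document}

\title{Optimal Iteration Complexities for \\ Overconstrained $\ell_\infty$ Regression}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how many iterations a randomized algorithm needs to solve $\min_x\|\mA x-b\|_\infty$ to relative error $\eps$ when $\mA\in\R^{n\times d}$ is very tall. An iteration is a product with $\mA$ or $\mA^\top$, or a high accuracy solve in $\mA^\top\mD\mA$ for a positive diagonal $\mD$. Reading $\poly(d)$ individual rows is not charged. We give an algorithm that takes $\Ot((d/\eps)^{1/4})$ iterations, where the previous bound was $\Ot(d^{1/3}\eps^{-2/3})$ (Jambulapati, Liu, Sidford 2022). We prove that this is optimal up to logarithmic factors for every $\eps\in[d^{-1/3},1]$.

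The lower bound also shows that linear programming in $d$ variables requires $\Omt(d^{1/3})$ linear system solves, and that $\ell_p$ regression for large $p$ requires $\Omt(d^{1/4-O(1/p)})$. It allows randomization, arbitrary weights and unlimited computation between iterations.

The algorithm runs width reduction on a sketch of the rows that is reused across many iterations. The lower bound hides the edges of a random cycle under sparse nonnegative noise.
\end{abstract}

\section{Introduction}
\label{sec:intro}

This paper studies the number of iterations needed to solve \emph{$\ell_\infty$ regression} with many more constraints than variables.

\begin{definition}[$\ell_\infty$ regression]
For a full-rank $\mA\in\R^{n\times d}$ with $n\ge d$ and $b\in\R^n$, let $\OPT=\min_x\|\mA x-b\|_\infty$. A point $x$ is \emph{$\eps$-accurate} if $\|\mA x-b\|_\infty\le(1+\eps)\OPT$.
\end{definition}

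For constant $\eps$ this is the limiting case of $\ell_p$ regression as $p\to\infty$, and for very small $\eps$ it captures linear programming. The leading methods for all of these problems reduce them to a sequence of weighted least squares problems, and much work has gone into shortening the sequence. For linear programming its length was reduced from $\Ot(\sqrt n)$ \cite{Ren88} to $\Ot(\sqrt d)$ \cite{LS19}. For approximate $\ell_\infty$ regression it was reduced from $\Ot(n^{1/3}\eps^{-O(1)})$ \cite{CMMP13,EV19,CJJJLST20} to $\Ot(d^{1/3}\eps^{-2/3})$ by Jambulapati, Liu and Sidford \cite{JLS22}.

This leaves two questions. Is the exponent $1/3$ the right one? Is any power of $d$ necessary, or could polylogarithmically many solves suffice? The second question is delicate for two reasons. A solve is a global operation that removes the ill-conditioning on which lower bounds for first-order methods rely. Moreover, the algorithms of \cite{LS19,JLS22} are randomized, so a lower bound that speaks to them must allow random probes of $\mA$. A few such probes already reveal every strongly correlated pair of rows.

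We answer both questions in the overconstrained regime, where reading $\poly(d)$ rows costs less than a single product with $\mA$. In this regime the right exponent is $1/4$. The lower bound applies in particular to algorithms that read no rows at all.

\subsection{Our Results}

We first say what is being counted. Fix a solver accuracy $\eta\in(0,1/2)$.

\begin{definition}[Access model]
\label{def:model}
An algorithm knows $n,d,b,\eps$ and accesses $\mA$ by the following adaptive operations.
\begin{itemize}
\item A \emph{right product} returns $\mA x$, and a \emph{left product} returns $\mA^\top y$.
\item A \emph{solve} takes a positive diagonal $\mD$ and $z\in\R^d$. With $\mH=\mA^\top\mD\mA$, it returns some $x$ such that $\|x-\mH^{-1}z\|_{\mH}\le\eta\|\mH^{-1}z\|_{\mH}$.
\item A \emph{read} returns one row of $\mA$.
\end{itemize}
Each product or solve is one \emph{iteration}. Other computation is over the reals and is unrestricted. The algorithm must succeed with any solver that meets the stated accuracy.
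\end{definition}

We use $\Ot$ and $\Omt$ to hide powers of $\log(n/\eps)$, and ``whp.''\ to mean with failure probability $n^{-c}$ for a constant $c$ of our choice.

\begin{theorem}[Upper bound]
\label{thm:upper}
For every $\eps\in(0,1]$, an $\eps$-accurate solution to $\ell_\infty$ regression can be found whp.\ with $\Ot((d/\eps)^{1/4})$ iterations and $\Ot(d^2+d^{3/2}\eps^{-1/2})$ reads. All iterations are right products.
\end{theorem}

The remaining work consists of $\Ot(n\sqrt{d/\eps})$ arithmetic operations and of computations on $\poly(d/\eps,\log n)$ numbers. The latter include convex programs, which we take to be solved exactly. So if the average row has at least $(d/\eps)^{1/4}$ nonzeros, the part of the cost that scales with $n$ is $\Ot((d/\eps)^{1/4}\nnz(\mA))$.

\begin{theorem}[Lower bound]
\label{thm:lower}
For every constant $C\ge1$ there is a constant $C'$ such that the following holds for all large $d$, some $n\le d^{C'}$, and all $\eps\in(0,1]$. Suppose a randomized algorithm makes at most $d^C$ reads and returns an $\eps$-accurate solution with probability $2/3$ on every $n\times d$ instance. Then its worst-case number of iterations is
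\[
\Omega\left(\frac{\min\{(d/\eps)^{1/4},\,d^{1/3}\}}{\log^3 d\cdot(\log^2 d+\log(1/\eta))}\right).
\]
\end{theorem}

From now on let $\log(1/\eta)\le\poly\log d$. The two theorems then give the iteration complexity $\widetilde\Theta((d/\eps)^{1/4})$ for all $\eps\in[d^{-1/3},1]$. The hard instance has two further consequences, again for randomized algorithms with $d^C$ reads and $n\le d^{C'}$.

\begin{corollary}[Linear programming]
\label{cor:lp}
Solving linear programs with $d$ variables and $\poly(d)$ constraints to inverse polynomial accuracy requires $\Omt(d^{1/3})$ iterations with the constraint matrix. This holds even if the feasible region lies between two known concentric balls whose radii have ratio $\poly(d)$.
\end{corollary}

\begin{corollary}[$\ell_p$ regression]
\label{cor:p}
For every $p\ge8C'$, minimizing $\|\mA x-b\|_p$ to within a factor of $2$ requires $\Omt(d^{1/4-C'/p})$ iterations.
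\end{corollary}

Several cases are not settled here. For $\eps<d^{-1/3}$ our bounds do not match. Theorem~\ref{thm:upper} is informative only when $n$ exceeds its number of reads, so it says nothing about nearly square matrices. Theorem~\ref{thm:lower} does not cover solves with $\eta=0$, and Corollary~\ref{cor:p} does not cover small $p$.

\subsection{Previous Work}

\paragraph{Regression:} Width reduction was introduced for maximum flow in \cite{CKMST11} and carried over to regression in \cite{CMMP13,AKPS19,EV19}. The use of Lewis weights in \cite{JLS22} replaced $n$ by $d$, giving $\Ot_p(d^{(p-2)/(3p-2)})$ iterations for $\ell_p$ and $\Ot(d^{1/3}\eps^{-2/3})$ for $\ell_\infty$. Later work recovered the latter bound by reweighted least squares \cite{ENV25} and extended the approach to block norms \cite{MP26}. For tall dense matrices, data structures give total time $\Ot(nd+\poly(d))$ \cite{BLSS20}. Like \cite{JLS22}, we count iterations and do not try to optimize running time.

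\paragraph{Matrix games and sketching:} Our main subroutine solves a game between a Euclidean ball of radius $R$ and a simplex to error $1$. With products alone, $\Ot(R^{2/3})$ suffice \cite{KOS26}, which matches a lower bound for deterministic algorithms \cite{KS25}. With reads we obtain $\Ot(R^{1/2})$. Trade-offs between full products and single rows are also studied in \cite{JKSW25}. Two of our ingredients are borrowed. Sampling from the violated constraints is Clarkson's idea \cite{Cla95}. Maintaining $\mA x$ by sketches at dyadic scales, and using exact row evaluations to keep the iterates independent of the sketches, follows Carmon, Jambulapati, Jin and Sidford \cite{CJJS24}.

\paragraph{Lower bounds:} Iteration lower bounds are known for particular families of interior point methods \cite{TY96,AGV22}. Oracle lower bounds are known for matrix games and for packing and covering programs under products alone \cite{KS25,DK26}. Our likelihood ratio argument for adaptive Gaussian measurements is in the spirit of \cite{SER18}. We know of no earlier polynomial lower bound for randomized algorithms that may solve systems with arbitrary diagonal weights.

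\subsection{Our Approach}

Consider constraints with unit normals, a feasible point of norm at most $R$, and a target violation of $1$. We keep the minimum norm point $x$ that satisfies the constraints read so far. In each of $N$ rounds we evaluate all constraints at $x$ and read a sample of the violated ones. The sampling ensures that each constraint is violated in only $O(\log n)$ rounds. The average iterate is therefore good provided no single violation is much larger than $N$.

Such large violations can be detected without touching $\mA$. An $m$-dimensional sketch of the rows costs $m$ products, and it estimates every constraint to error $N$ while $x$ stays within distance about $N\sqrt m$ of a point where the constraints were evaluated. The squared movements of $x$ sum to at most $R^2$, so about $R^2/(N^2m)$ further evaluations suffice. Taking $N=m=\sqrt R$ balances the three costs. Lewis weights alone would give $R^2=d/\eps^2$. We obtain $R^2=\Ot(d/\eps)$ by maintaining an ellipsoid adapted to the set of near-optimal points.

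For the lower bound we place a random cycle on the $d$ coordinates. The constraints force $x_1\approx1$, allow $x$ to drop by only $O(1/T)$ along each edge, and force most coordinates to be small. A solution therefore reveals $\Omega(T)$ consecutive edges. Each edge constraint is added to a few out of very many rows of noise, and each noise row has about $k$ nonnegative entries.

The parameter $k$ must meet two demands. The noise has mean about $kT/d$ on the solution, and this must be at most $\eps$. Nonnegativity is what lets us bound only the mean: a row that meets the support of the solution moves away from its tight side. The noise must also hide edge coefficients of size $\eps T$ from $T$ products, which needs $k\gtrsim T(\eps T)^2$. Together these give $T^4\approx d/\eps$.

A product can still uncover the edges at a small set of coordinates. We show that it can do essentially nothing else, so the algorithm is left following pointers around the cycle. Solves add little power, because each one can be simulated with reads and a few products.

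\subsection{Paper Organization}

Section~\ref{sec:prelim} collects the tools we use. Section~\ref{sec:upper} proves Theorem~\ref{thm:upper}. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower} and its corollaries, and is independent of Section~\ref{sec:upper}. Two short proofs are deferred to Appendix~\ref{sec:app}.

\section{Preliminaries}
\label{sec:prelim}

\subsection{General Notation}

Matrices are bold capitals, $a_i^\top$ is row $i$ of $\mA$, and $e_i$ is a standard basis vector. We write $\|x\|_{\mH}^2=x^\top\mH x$ and use $\preceq$ for the semidefinite order. The residual of row $i$ is $r_i(x)=a_i^\top x-b_i$.

\subsection{Row Sampling}

The repeated halving algorithm of \cite{CLMMPS15} has $O(\log n)$ levels. Each level estimates leverage scores with $O(\log n)$ right products and then reads $O(d\log n)$ sampled rows. In our model its guarantee is as follows.

\begin{fact}[Spectral approximation \cite{CLMMPS15}]
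\label{fact:spectral}
For any $\mB\in\R^{n\times d}$ and constant $c>0$, using $O(\log^2n)$ right products and $O(d\log^2n)$ reads one can compute whp.\ a matrix $\widetilde\mH$ with $(1-c)\mB^\top\mB\preceq\widetilde\mH\preceq(1+c)\mB^\top\mB$.
\end{fact}

We derive three consequences in Appendix~\ref{sec:app}.

\begin{lemma}
\label{lem:sim}
Each of the following can be done whp.\ with $\Ot(d)$ reads and the stated number of products.
\begin{enumerate}
\item[(a)] Answer a solve, with $O(\log^2n+\log(1/\eta))$ products.
\item[(b)] Find $\mH_0\succ0$ such that $a_i^\top\mH_0^{-1}a_i\le1$ for all $i$ and $\|x\|_{\mH_0}^2\le4d\|\mA x\|_\infty^2$ for all $x$, with $\Ot(1)$ right products.
\item[(c)] Find $x_0$ such that $\|\mA x_0-b\|_2^2\le2\min_x\|\mA x-b\|_2^2$, with $\Ot(1)$ right products.
\end{enumerate}
\end{lemma}

\subsection{Nets and Sketches}

\begin{fact}[Nets \cite{HW87}]
\label{fact:net}
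Let a family of subsets of a finite set $V$ have VC dimension $h$, and let $\theta\in(0,1/2]$. A uniform sample of $O(\theta^{-1}(h\log(h/\theta)+\log n))$ elements is whp.\ a \emph{$\theta$-net}: it meets every member of the family that has more than $\theta|V|$ elements. Halfspaces in $\R^h$ have VC dimension $h+1$.
\end{fact}

\begin{fact}[Gaussian sketches]
\label{fact:jl}
Fix $c,w\in\R^d$ and $1\le\ell\le m$. If $\mG\in\R^{d\times m}$ has independent $N(0,1/m)$ entries, then $|c^\top\mG\mG^\top w-c^\top w|\le O(\sqrt{\ell/m})\|c\|_2\|w\|_2$ with probability at least $1-e^{-\ell}$.
\end{fact}

The next property of exponential shifts is from \cite{MPVX15}. Its proof is also in the appendix.

\begin{lemma}
\label{lem:exp}
Let $u_i$ be finitely many reals and $E_i$ independent exponential variables of mean $1$. The probability that more than $t$ of the values $u_i+E_i$ lie within $4$ of the largest is at most $(1-e^{-4})^t$.
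\end{lemma}

\section{Sketched Width Reduction Algorithm}
\label{sec:upper}

This section proves Theorem~\ref{thm:upper}. We first solve a feasibility problem in Euclidean geometry, and then reduce regression to polylogarithmically many instances of it.

\subsection{Relaxed feasibility}

\begin{prob}[Relaxed feasibility]
\label{prob:feas}
There are $2n$ constraints $v_i(x):=c_i^\top x-\beta_i\le0$ with $\|c_i\|_2\le1$ and feasible set $P$. The $\beta_i$ are known, a product returns $(c_i^\top x)_i$, and a read returns one $c_i$. We are given $R\ge1$ and a closed function $f:\R^d\to\R\cup\{\infty\}$ such that $f(x)-\|x\|_2^2$ is convex and $\min_Pf-\min_{\R^d}f\le R^2$. The task is to find points $x_1,\dots,x_N$, each minimizing $f$ subject to some subset of the constraints, whose mean $\bar x$ has $v_i(\bar x)\le1$ for all $i$.
\end{prob}

\begin{lemma}
\label{lem:feas}
Problem~\ref{prob:feas} can be solved whp.\ with $\Ot(\sqrt R)$ products and $\Ot(dR)$ reads, where $\Ot$ also hides powers of $\log R$. The arithmetic on vectors of length $2n$ totals $\Ot(nR)$.
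\end{lemma}

We use Algorithm~\ref{alg:boost}. We first analyze it as though line~\ref{line:argmax} were free, and then implement that line.

\begin{algorithm}[ht]
\caption{$\textsc{SketchedBoost}$. At all times $x$ is the minimizer of $f$ subject to the constraints in $S$, all of which have been read.}
\label{alg:boost}
$\ell\gets\lceil C_0\log(2nR)\rceil$ for a large constant $C_0$;\quad $\rho\gets\lceil\sqrt R\rceil$;\quad $N\gets\rho\ell$;\quad $\sigma\gets\rho/(2\ell)$;\quad $S\gets\emptyset$\;
\For{$t=1,\dots,N$}{
  \While{true}{
    Draw fresh exponentials $E_i$ of mean $1$ and set $j\gets\arg\max_i\,(v_i(x)+\sigma E_i)$\label{line:argmax}\;
    If $v_j(x)\le\rho/2$, leave the while loop. Otherwise add $j$ to $S$ (\emph{boosting step})\;
  }
  $x_t\gets x$, and evaluate $v(x_t)$ with one product\;
  For each $k\ge1$, let $V_{t,k}$ be the set of constraints violated by $x_t$ and by exactly $k-1$ of $x_1,\dots,x_{t-1}$\;
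  Add to $S$ a $\frac1{2N}$-net of each nonempty $V_{t,k}$ for the sets $\{i:v_i(y)>0\}$, $y\in\R^d$\;
}
\Return $x_1,\dots,x_N$\;
\end{algorithm}

The set $S$ only grows. Hence, by strong convexity, any iterate $x$ and any later iterate $x'$ satisfy
\begin{equation}
\label{eq:growth}
\|x'-x\|_2^2\le f(x')-f(x),\qquad f(x')\le\min f+R^2.
\end{equation}

\begin{lemma}[Correctness]
\label{lem:correct}
There are at most $4R$ boosting steps, and whp.\ $v_i(\bar x)\le1$ for all $i$.
\end{lemma}
\begin{proof}
A boosting step moves $x$ by more than $\rho/2$. By \eqref{eq:growth} there are at most $4R^2/\rho^2\le4R$ such steps. Whp.\ all exponentials drawn are at most $\ell$. When the while loop ends we therefore have $v_i(x_t)\le v_j(x_t)+\sigma\ell\le\rho$ for every $i$.

Let $U_k=\bigcup_tV_{t,k}$. This is a disjoint union, and it consists of the constraints violated by at least $k$ of the outputs. Every $x_{t'}$ with $t'>t$ satisfies the net of $V_{t,k}$, so it violates at most $|V_{t,k}|/(2N)$ members of $V_{t,k}$. Summing over $t'$ and $t$ gives $|U_{k+1}|\le|U_k|/2$. So each constraint is violated by at most $\log_2(2n)+1\le\ell$ outputs, and $v_i(\bar x)\le\ell\rho/N=1$.
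\end{proof}

\begin{lemma}[Finding the maximizer]
\label{lem:argmax}
Whp.\ all executions of line~\ref{line:argmax} can be carried out exactly with a total of $\Ot(\rho)$ products, $\Ot(R)$ reads and $\Ot(nR)$ arithmetic operations.
\end{lemma}
\begin{proof}
Normalize $\min f=0$ and let $J=\lceil\log_2\rho\rceil$. For the current iterate $x$ and $0\le k\le J$, let $z_k$ be the earliest iterate with
\[
\lfloor f(z_k)/(2^k\rho^2)\rfloor=\lfloor f(x)/(2^k\rho^2)\rfloor,
\]
and put $z_{-1}=x$. Dyadic intervals are nested, so \eqref{eq:growth} gives $\|z_{k-1}-z_k\|_2^2\le2^k\rho^2$. Over the whole run $z_k$ takes at most $R/2^k+1$ values.

At the start, draw sketches $\mG_k$ as in Fact~\ref{fact:jl} with $m_k=\Theta(2^k\ell^5)$ columns. Compute all $c_i^\top\mG_k$ with $\sum_km_k=\Ot(\rho)$ products. Evaluate $v(z_J)$ with one product whenever $z_J$ changes, which happens at most $\rho+1$ times. Maintain
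\[
\hat v_i=v_i(z_J)+\sum_{k=0}^Jc_i^\top\mG_k\mG_k^\top(z_{k-1}-z_k).
\]
To execute line~\ref{line:argmax}, read every constraint for which $\hat v_i+\sigma E_i$ is within $2\sigma$ of its maximum. Among these, return the one with the largest exact value $v_i(x)+\sigma E_i$.

Consider the ideal run of Algorithm~\ref{alg:boost}, in which line~\ref{line:argmax} is evaluated exactly. It has $O(R+N)$ iterates, and they are independent of the sketches. By Fact~\ref{fact:jl} and a union bound, whp.\ each of the $J+1\le\ell$ terms has error at most $\sigma/\ell$, for all $i$ and all iterates of the ideal run. Then $|\hat v_i-v_i(x)|\le\sigma$, so the true maximizer is among the constraints read. By induction the implemented run equals the ideal run.

Every constraint read has $v_i(x)+\sigma E_i$ within $4\sigma$ of the true maximum. By Lemma~\ref{lem:exp}, whp.\ there are $O(\ell)$ such constraints in each of the at most $4R+N$ executions. Finally, term $k$ of $\hat v$ costs $O(nm_k)$ operations and is recomputed only when $z_{k-1}$ changes. Each level therefore costs $\Ot(nR)$ in total.
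\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:feas}]
Combine Lemmas~\ref{lem:correct} and~\ref{lem:argmax}. The other lines use $N$ products and at most $N\ell$ nets. By Fact~\ref{fact:net} each net has size $\Ot(dN)$, for a total of $\Ot(dR)$ reads.
\end{proof}

\subsection{Rounding the near-optimal set}

In this subsection we assume $\OPT\le1$ and fix $x_\star$ with $\|\mA x_\star-b\|_\infty\le1$. Define
\[
\K_\gamma=\{x:r_i(x)^2\le1+\gamma\text{ for all }i\},\qquad L=\lceil\log_2n\rceil+1,\qquad\Delta=216L^2d.
\]

\begin{definition}[Rounding]
A pair $(x_0,\mH)$ with $\mH\succ0$ is a \emph{$\gamma$-rounding} if $x_0\in\K_\gamma$,
\[
a_i^\top\mH^{-1}a_i\le1+2\gamma-r_i(x_0)^2\ \text{ for all }i,\qquad\text{and}\qquad\|x-x'\|_{\mH}^2\le\Delta\ \text{ for all }x,x'\in\K_\gamma.
\]
\end{definition}

A nearly tight row thus has norm $O(\sqrt\gamma)$, whereas Lewis weights only bound its norm by $1$. This is where the better dependence on $\eps$ comes from. The next lemma produces the row bound at a smaller $\gamma$ for half of any given set of rows.

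\begin{lemma}[Covering half the rows]
\label{lem:half}
Let $\gamma\ge\eps/3$ and $\gamma'=3\gamma/4$. Given a $\gamma$-rounding and $U\subseteq[n]$, one call to Lemma~\ref{lem:feas} with $R^2=\Ot(d/\eps)$ and $\Ot(d^2)$ further reads give whp.\ a point $y$ and a matrix $\bar\mM\succ0$ such that
\begin{enumerate}
\item[(i)] $y\in\K_{\gamma'}$;
\item[(ii)] $\|x-x'\|_{\bar\mM^{-1}}^2\le54d$ for all $x,x'\in\K_{\gamma'}$;
\item[(iii)] $a_i^\top\bar\mM a_i\le2(1+2\gamma'-r_i(y)^2)$ for at least half of the $i\in U$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the following constraint on a pair $(x,\mM)$:
\begin{equation}
\label{eq:lift}
r_i(x)^2+a_i^\top\mM a_i\le1+2\gamma.
\end{equation}
It is convex in $(x,\mM)$, and linear in the pairwise products of the entries of $(a_i,b_i)$. By Fact~\ref{fact:net} we can read a set $U'\subseteq U$ of $\Ot(d^2)$ rows such that any pair satisfying \eqref{eq:lift} on $U'$ satisfies it on at least half of $U$. Put
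\[
F(x,\mM)=\frac d\Delta\|x-x_0\|_{\mH}^2-\log\det\mM.
\]
Let $f(x)$ be the minimum of $F(x,\mM)$ over all $0\preceq\mM\preceq\Delta\mH^{-1}$ satisfying \eqref{eq:lift} on $U'$, with $f(x)=\infty$ if there is none. Let $P=\K_{\gamma/4}$. The pair $(x_\star,\frac\gamma{1+2\gamma}\mH^{-1})$ is feasible, so
\[
\min_Pf-\min f\le d+d\log(\Delta(2+1/\gamma)).
\]

Write $s_i=1+2\gamma-r_i(x_0)^2\in[\gamma,1+2\gamma]$ and $\tau_i=s_i/(12\sqrt{1+2\gamma})$. Describe $P$ by the $2n$ constraints $(\pm r_i(x)-\sqrt{1+\gamma/4})/\tau_i\le0$. Their normals have $\mH^{-1}$-norm at most $\sqrt{s_i}/\tau_i\le\Lambda:=12\sqrt{2+1/\gamma}$. In the coordinates $\Lambda\mH^{1/2}(x-x_0)$, these constraints and the function $(\Lambda^2\Delta/d)f$ form an instance of Problem~\ref{prob:feas} with
\[
R^2=\Lambda^2\Delta\bigl(1+\log(\Delta(2+1/\gamma))\bigr)=\Ot(d/\eps).
\]
Let $x_1,\dots,x_N$ be its solution and let $\mM_t$ attain $f(x_t)$. Let $\bar x$ and $\bar\mM$ be the means, and set $y=(\bar x+x_0)/2$.

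For (i), we have $|r_i(\bar x)|\le\sqrt{1+\gamma/4}+\tau_i$, and hence $r_i(\bar x)^2\le1+\gamma/4+s_i/4$. By convexity,
\[
r_i(y)^2\le\tfrac12(1+\gamma/4+s_i/4)+\tfrac12(1+2\gamma-s_i)=1+\tfrac98\gamma-\tfrac38s_i\le1+\gamma'.
\]

For (ii), first let $x,x'\in P$. Put $\tilde x=(x+x')/2$ and $\widetilde\mM=\frac14(x-x')(x-x')^\top$. Then
\[
r_i(\tilde x)^2+a_i^\top\widetilde\mM a_i=\tfrac12\bigl(r_i(x)^2+r_i(x')^2\bigr)\le1+\gamma/4,
\]
and $\widetilde\mM\preceq\Delta\mH^{-1}$ by the diameter bound. So $(\tilde x,\widetilde\mM)$ belongs to the convex set over which $(x_t,\mM_t)$ minimizes $F$. First-order optimality gives
\[
\tr(\mM_t^{-1}\widetilde\mM)-d\le\frac{2d}\Delta(x_t-x_0)^\top\mH(\tilde x-x_t)\le\frac d{2\Delta}\|\tilde x-x_0\|_{\mH}^2\le\frac d2.
\]
Thus $\|x-x'\|^2_{\mM_t^{-1}}\le6d$. The same bound holds for $\bar\mM^{-1}\preceq\frac1N\sum_t\mM_t^{-1}$. By convexity of $r_i^2$, the map $x\mapsto x_\star+(x-x_\star)/3$ sends $\K_{\gamma'}$ into $P$. This costs a factor of $9$ and proves (ii).

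For (iii), the pair $(\bar x,\bar\mM)$ satisfies \eqref{eq:lift} on $U'$, and hence on half of $U$. For these rows,
\[
1+2\gamma'-r_i(y)^2\ge1+\tfrac32\gamma-\tfrac12(1+\gamma)-\tfrac12r_i(\bar x)^2=\tfrac12\bigl(1+2\gamma-r_i(\bar x)^2\bigr)\ge\tfrac12a_i^\top\bar\mM a_i.\qedhere
\]
\end{proof}

\begin{lemma}[Improving a rounding]
\label{lem:phase}
For $\gamma\ge\eps/3$, a $\gamma$-rounding can be turned whp.\ into a $(3\gamma/4)$-rounding with $L$ calls to Lemma~\ref{lem:half} and $\Ot(1)$ further right products.
\end{lemma}
\begin{proof}
Write $s'_i(x)=1+2\gamma'-r_i(x)^2$ and start from $U=[n]$. In round $k\le L$, obtain $(y_k,\bar\mM_k)$ from Lemma~\ref{lem:half}. By Fact~\ref{fact:jl}, $O(\log n)$ products give estimates $q_i$ with $a_i^\top\bar\mM_ka_i\le q_i\le2a_i^\top\bar\mM_ka_i$. Remove from $U$ all rows with $q_i\le4s'_i(y_k)$. By (iii) this removes at least half of $U$, so $U$ is empty after $L$ rounds.

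Return $x_0'=\frac1L\sum_ky_k\in\K_{\gamma'}$ and $\mH'=4L\sum_k\bar\mM_k^{-1}$. The function $s'_i$ is concave, and it is nonnegative at every $y_k$. If row $i$ was removed in round $k$, then
\[
a_i^\top\mH'^{-1}a_i\le\frac{a_i^\top\bar\mM_ka_i}{4L}\le\frac{s_i'(y_k)}L\le s_i'(x_0').
\]
By (ii), the squared $\mH'$-diameter of $\K_{\gamma'}$ is at most $4L^2\cdot54d=\Delta$.
\end{proof}

\subsection{The full algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Suppose first that $\OPT\le1$. Take $\mH_0$ and $x_0$ from Lemma~\ref{lem:sim} and let $\gamma=2n$. Then $(x_0,\mH_0/\gamma)$ is a $\gamma$-rounding. Indeed, $r_i(x_0)^2\le2n$, the squared row norms are at most $\gamma$, and the squared diameter is at most $16d(1+\gamma)/\gamma\le\Delta$. After $O(\log(n/\eps))$ applications of Lemma~\ref{lem:phase} we have $\gamma\le\eps/3$, and hence a point with residual at most $1+\eps/3$. Since $R=\Ot(\sqrt{d/\eps})$, the costs are those stated in the theorem.

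In general, $u=\|\mA x_0-b\|_\infty$ satisfies $\OPT\le u\le\sqrt{2n}\,\OPT$, and we may assume $u>0$. For a guess $g$, run the procedure above on $b/g$. Abort it if it exceeds its budget or meets an infeasible program. One product checks whether it has produced a point of residual at most $(1+\eps/3)g$ for $b$. Every guess $g\ge\OPT$ passes whp. Binary search over a geometric grid of ratio $1+\eps/3$ finds a guess that passes and whose lower neighbor fails. The corresponding point has residual at most $(1+\eps/3)^2\OPT\le(1+\eps)\OPT$.
\end{proof}

\section{Lower Bound from a Hidden Cycle}
\label{sec:lower}

This section proves Theorem~\ref{thm:lower}. A read is a left product with $y=e_i$, and Lemma~\ref{lem:sim}(a) eliminates solves. It is therefore enough to treat products. Let $\eps\in[d^{-1/3},1]$, and let $Q'\le\poly(d)$ be a positive integer that bounds the number of left products. Set
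\[
T=\lfloor(d/\eps)^{1/4}\rfloor,\qquad n_0=d^{100}Q'^4,\qquad\ell=\lceil10\ln n_0\rceil.
\]
Throughout, $d$ is large and $o(1)$ refers to $d\to\infty$.

\begin{lemma}
\label{lem:main}
There are a vector $b$ and a distribution of full-rank matrices $\mA$ with $n=d^6n_0+d+1$ rows such that $\OPT\le1$ with probability $1-o(1)$ and the following holds. Let $1\le\alpha\le\sqrt d/(200T)$. An algorithm that makes $Q\le T/(30000\ell^3)$ right products and $Q'$ left products outputs $x$ with $\|\mA x-b\|_\infty\le1+\alpha\eps$ with probability at most $160\alpha(Q+1)/T+o(1)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We may assume $\eps\ge d^{-1/3}$, since decreasing $\eps$ makes the problem harder. Take an algorithm with $t$ iterations and answer its solves by Lemma~\ref{lem:sim}(a). This gives an algorithm with $Q=O(t(\log^2d+\log(1/\eta)))$ right products that succeeds with probability $2/3-o(1)$. Suppose $Q\le T/(30000\ell^3)$. Then its reads and left products number at most $Q'=\lceil d^{C+2}\rceil$. Lemma~\ref{lem:main} with $\alpha=1$ bounds its success probability by $o(1)$, a contradiction.
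\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:lp} and~\ref{cor:p}]
For Corollary~\ref{cor:lp}, take $\eps=d^{-1/3}$ and minimize $t$ subject to $-t\le r_i(x)\le t$ and $t\le4T$. Products and reads for this constraint matrix reduce to those for $\mA$, and its solves are again covered by Lemma~\ref{lem:sim}(a). A feasible point within $\eps$ of optimal has residual at most $1+\eps$, so the preceding proof applies. In the construction below, every constraint has slack at least $T$ at $(x,t)=(0,3T)$, all rows have norm $\poly(d)$ with probability $1-o(1)$, and feasible points have $\|x\|_2\le8T^2$. This gives the two balls.

For Corollary~\ref{cor:p}, take $\eps=1$. When $\OPT\le1$, a $2$-approximate $\ell_p$ solution has $\|\mA x-b\|_\infty\le2n^{1/p}$. Apply Lemma~\ref{lem:main} with $\alpha=2n^{1/p}\le2d^{1/8}$ to obtain $Q=\Omt(T/\alpha)$.
\end{proof}

\subsection{The hard instance}

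Let $k=\lfloor\eps d/T\rfloor$. The range of $\eps$ and the inequality $d\ge\eps T^4$ give
\begin{equation}
\label{eq:params}
d^{1/4}/2\le T\le d^{1/3},\qquad\eps T\ge1/2,\qquad\eps^2T^3/2\le k\le d.
\end{equation}
A \emph{list} is an element of $[d]^k$. To draw a \emph{noise row} $g\in\R^d$, first draw $\ell$ independent uniform lists, and let $h_j$ be the total number of occurrences of $j$ in them. Then set
\[
g_j=\frac1{12\ell}\Bigl(h_j+\xi_j\sqrt{h_j/\ell}\Bigr)+d^{-2}\xi_j',
\]
where the $\xi_j,\xi'_j$ are independent standard Gaussians. Given the lists, the entries are independent Gaussians with variances $h_j/(144\ell^3)+d^{-4}\in[d^{-4},d]$.

Let $\pi$ be a uniformly random cyclic permutation of $[d]$, viewed as a directed cycle through all coordinates. Put $\delta_u=\frac{\eps T}4(e_{\pi(u)}-e_u)$. The instance has three kinds of rows.
\begin{itemize}
\item For each $u\in[d]$ there are $d^5$ \emph{blocks}. Each consists of $n_0$ independent noise rows, with $\delta_u$ added to one uniformly random row, called the \emph{planted} row. All these rows have $b_i=1-\eps/2$.
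\item One row has residual $2T(x_1-1)$.
\item There are $d$ rows with residual vector $\mF x/(2T)$. Here $\mF$ is the discrete cosine transform, scaled so that $\mF^\top\mF=d\mI$. Its entries have magnitude at most $\sqrt2$ and its first row is all ones.
\end{itemize}
The last rows make $\mA$ full-rank. We give the algorithm all the lists for free.

\begin{lemma}[Solutions reveal a path]
\label{lem:path}
With probability $1-o(1)$ we have $\OPT\le1$, and every $x$ with $\|\mA x-b\|_\infty\le1+\alpha\eps$ has the following property. The set $\{j:x_j\ge1/4\}$ has size at most $d/100$ and contains $\pi^t(1)$ for all $0\le t\le T/(32\alpha)$.
\end{lemma}
\begin{proof}
Let $x^\circ_u=\max\{0,1-\mathrm{dist}(1,u)/T\}$, where distance is measured on the undirected cycle. Then $\|x^\circ\|_1=T$ and $|\delta_u^\top x^\circ|\le\eps/4$. For a noise row, $\sum_jh_jx_j^\circ$ is a sum of independent $[0,1]$ variables with mean $\ell kT/d\le\ell$. It exceeds $6\ell$ with probability at most $2^{-6\ell}$. So with probability $1-o(1)$ every row has $\sum_jh_jx^\circ_j\le6\ell$ and all $|\xi_j|,|\xi_j'|\le\sqrt\ell$.

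On this event the first term of $g_j$ lies in $[0,h_j/(6\ell)]$. Hence $g^\top x^\circ\in[-\eps/4,1+\eps/4]$, and every block row has residual in $[-1,\eps]$. The other rows have residual at most $1$ in magnitude. Thus $\OPT\le1$.

A noise row has mean $\frac k{12d}\vec1$, and each entry has variance at most $1$. Let $\bar g_u$ be the average noise in the $d^5$ planted rows for $u$. Then $\E\|\bar g_u-\frac k{12d}\vec1\|_2^2\le d^{-4}$. By Markov's inequality, with probability at least $1-1/d$ we have $\|\bar g_u-\frac k{12d}\vec1\|_2\le1/d$ for all $u$.

Now let $x$ have residual at most $1+\alpha\eps\le2\alpha$. The last rows give $\|x\|_2\le4\alpha T$ and $\vec1^{\,\top}x\le4\alpha T$. So at most $256\alpha^2T^2\le d/100$ coordinates reach $1/4$, and
\[
\bar g_u^\top x\le\frac{\alpha kT}{3d}+\frac{4\alpha T}d\le\frac{\alpha\eps}2.
\]
Every planted row has $a_i^\top x\ge-\eps/2-\alpha\eps$. Averaging the planted rows for $u$ gives $\delta_u^\top x\ge-2\alpha\eps$, that is, $x_{\pi(u)}\ge x_u-8\alpha/T$. Finally $x_1\ge1-\alpha/T\ge1/2$, because $\alpha\le T/50$ by \eqref{eq:params}. The claim follows by walking along the cycle from $1$.
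\end{proof}

\subsection{Exposed coordinates}

We next identify the coordinates at which right products can see through the noise. Let $\beta=1/(36\ell^3\eps^2T^2)$. By \eqref{eq:params} we have $\beta\le1$ and $\beta k\ge T/(72\ell^3)$.

\begin{definition}[Exposure]
Let $X\subseteq\R^d$ be a subspace. A list $(j_1,\dots,j_k)$ \emph{shields} $u$ from $X$ if $x_u^2\le\beta\sum_sx_{j_s}^2$ for all $x\in X$. The coordinate $u$ is \emph{exposed} if a uniform list shields it with probability less than $1/2$. We write $\mathcal E(X)$ for the set of exposed coordinates.
\end{definition}

The set $\mathcal E(X)$ can only grow as $X$ grows.

\begin{lemma}[Few coordinates are exposed]
\label{lem:few}
If $\dim X\le T/(30000\ell^3)$, then $|\mathcal E(X)|\le d/100$.
\end{lemma}
\begin{proof}
Draw $u,j_1,\dots,j_k$ independently and uniformly, and take the corresponding $k+1$ rows of a basis matrix of $X$. Their leverage scores sum to at most $\dim X$. By symmetry the score of the first row has mean at most $\dim X/k$. This score is the supremum over $x\in X$ of $x_u^2/(x_u^2+\sum_sx_{j_s}^2)$, with $0/0=0$. It exceeds $\beta/2$ whenever the list fails to shield $u$. So failure has probability at most $2\dim X/(\beta k)$, and
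\[
\frac{|\mathcal E(X)|}d\le\frac{4\dim X}{\beta k}\le\frac{288\,\ell^3\dim X}T\le\frac1{100}.\qedhere
\]
\end{proof}

Fix the lists. We say that a noise row $g$ \emph{masks} $\delta$ on $X$ if $(\delta^\top x)^2\le\Var(g^\top x)$ for all $x\in X$. The algorithm chooses $X$ after seeing the lists, so we need a statement that holds for all subspaces at once.

\begin{lemma}[Unexposed edges are masked]
\label{lem:mask}
With probability $1-o(1)$ over the lists, the following holds for every block, every subspace $X$, and all $u,v\notin\mathcal E(X)$. All but $2\sqrt{n_0}$ rows of the block mask $\frac{\eps T}4(e_v-e_u)$ on $X$.
\end{lemma}
\begin{proof}
Suppose one list of a row shields $u$ and one shields $v$. Then for all $x\in X$,
\[
\frac{\eps^2T^2}{16}(x_v-x_u)^2\le\frac{\eps^2T^2\beta}4\sum_jh_jx_j^2=\sum_j\frac{h_jx_j^2}{144\ell^3}\le\Var(g^\top x).
\]
It therefore suffices to show that for $u\notin\mathcal E(X)$, at most $\sqrt{n_0}$ rows of the block have no list shielding $u$. For fixed $X$ and $u$, the rows fail independently, each with probability at most $2^{-\ell}$. More than $\sqrt{n_0}$ of them fail with probability at most $(n_02^{-\ell})^{\sqrt{n_0}}\le2^{-\sqrt{n_0}}$.

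This event depends on $X$ only through the family of lists that shield $u$, so we count these families. Write $X$ as the column span of $\mZ\in\R^{d\times d}$. A list shields $u$ exactly when
\[
\mZ^\top\Bigl(\beta\sum_se_{j_s}e_{j_s}^\top-e_ue_u^\top\Bigr)\mZ\succeq0.
\]
This is decided by the signs of the coefficients of the characteristic polynomial. Over all lists, these coefficients are at most $d^{d+1}$ polynomials of degree at most $2d$ in $d^2$ variables. In general, $s\ge m$ polynomials of degree at most $D$ in $m$ variables have at most $(O(Ds/m))^m$ sign vectors in $\{-,0,+\}^s$ \cite{War68,PR93}. So there are $2^{O(d^3\log d)}$ families. A union bound over the families, the coordinates $u$ and the blocks finishes the proof.
\end{proof}

\subsection{Hiding a planted row}

Let $\mG\in\R^{n_0\times d}$ be the noise in one block, with its lists fixed. Its mean is known, so we subtract it. Give matrices the inner product
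\[
\langle\mU,\mV\rangle=\sum_{i,j}\frac{\mU_{ij}\mV_{ij}}{\Var(\mG_{ij})},
\]
and write $\|\cdot\|$ for the associated norm. In this space $\mG$ is a standard Gaussian.

Consider an adaptive procedure that makes products with the block. Its \emph{transcript} consists of its random choices and the answers it receives. Let $X$ and $Y$ be the spans of its right and left queries. Let $\Pi$ be the orthogonal projection whose kernel is
\[
\mathcal N=\{\mU:\ \mU x=0\text{ for }x\in X,\ \ \mU^\top y=0\text{ for }y\in Y\}.
\]
Split the products into scalar measurements and orthonormalize these in order. If the block is $\mG+\mU$, then given the past, each new measurement is Gaussian with variance $1$, and its mean is the same measurement of $\mU$. This has two standard consequences. First, the likelihood ratio of the transcript under $\mG+\mU$ against $\mG$ is
\begin{equation}
\label{eq:lr}
L(\mU)=\exp\bigl(\langle\mB,\mU\rangle-\tfrac12\|\Pi\mU\|^2\bigr),
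\end{equation}
where $\mB$ is the projection of the block by $\Pi$, which the transcript determines. Second, given the transcript, the block is distributed as
\begin{equation}
\label{eq:post}
\mB+(\mathrm{Id}-\Pi)\mU+\text{a standard Gaussian on }\mathcal N.
\end{equation}

\begin{lemma}[A masked row is invisible]
\label{lem:invisible}
Let $\|\delta\|_2\le\sqrt d$ and let $I$ be uniform in $[n_0]$. Suppose the procedure makes at most $Q'$ left products, and that in every execution all but $2\sqrt{n_0}$ rows mask $\delta$ on $X$. Then its transcripts on $\mG$ and on $\mG+e_I\delta^\top$ have total variation distance $O(n_0^{-1/16})$.
\end{lemma}
\begin{proof}
Write $\mU_i=e_i\delta^\top$ and $L_i=L(\mU_i)$. Use $\Pr_0$ and $\E_0$ for the block $\mG$, and $\Pr_i$ for $\mG+\mU_i$. By \eqref{eq:lr},
\begin{equation}
\label{eq:second}
L_iL_j=L(\mU_i+\mU_j)\,e^{\langle\Pi\mU_i,\Pi\mU_j\rangle},\qquad\E_0L(\mU_i+\mU_j)=1.
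\end{equation}
Let $\mP_Y$ be the Euclidean projection onto $Y$. Call row $i$ \emph{good} if it masks $\delta$ on $X$ and $\|\mP_Ye_i\|_2^2\le Q'/\sqrt{n_0}$. Since $\tr\,\mP_Y\le Q'$, at most $3\sqrt{n_0}$ rows are bad. A row that becomes bad stays bad.

\emph{Projections of good rows.} Let $\Pi_X$ be the projection defined by the right queries alone. It acts on each row separately, so $\Pi_X\mU_i$ is supported on row $i$. For good $i$,
\[
\|\Pi_X\mU_i\|^2=\sup_{x\in X\setminus\{0\}}\frac{(\delta^\top x)^2}{\Var((\mG x)_i)}\le1.
\]
Write $\mU_i-\Pi_X\mU_i=e_iw^\top$, where $w\perp X$. The variances lie in $[d^{-4},d]$, so $\|w\|_2\le\sqrt d\,\|\mU_i\|\le d^3$. The matrix $(e_i-\mP_Ye_i)w^\top$ belongs to $\mathcal N$. Therefore
\[
\|\Pi\mU_i-\Pi_X\mU_i\|=\|\Pi(\mP_Ye_iw^\top)\|\le d^5\|\mP_Ye_i\|_2\le n_0^{-1/8}.
\]
It follows that good rows $i\ne j$ satisfy
\begin{equation}
\label{eq:good}
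\|\Pi\mU_i\|\le2,\qquad|\langle\Pi\mU_i,\Pi\mU_j\rangle|\le3n_0^{-1/8}.
\end{equation}

\emph{The planted row is usually good.} Fix $i$. Stop the procedure when it asks a query that would make row $i$ bad, before that query is answered. The stopped transcript determines whether $i$ ever becomes bad. By \eqref{eq:second} and \eqref{eq:good}, its likelihood ratio has second moment at most $e^4$. Cauchy--Schwarz gives $\Pr_i[i\text{ bad}]\le e^2\Pr_0[i\text{ bad}]^{1/2}$. By concavity,
\[
\frac1{n_0}\sum_i\Pr\nolimits_i[i\text{ bad}]\le e^2\bigl(3/\sqrt{n_0}\bigr)^{1/2}=O(n_0^{-1/4}).
\]

\emph{The second moment.} Let $Z=n_0^{-1}\sum_iL_i\mathbf1[i\text{ good}]$. The last display says that $\E_0Z\ge1-O(n_0^{-1/4})$. By \eqref{eq:second} and \eqref{eq:good},
\[
\E_0Z^2\le\exp(3n_0^{-1/8})+e^4/n_0.
\]
Hence $\E_0(Z-1)^2=O(n_0^{-1/8})$. The likelihood ratio of the mixture is $n_0^{-1}\sum_iL_i\ge Z$. So the total variation distance is at most $\E_0(1-Z)_+=O(n_0^{-1/16})$.
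\end{proof}

The lemma lets us postpone planting an edge until it is exposed. A \emph{lazy block} for $u$ initially answers products using only its noise $\mG$. It \emph{wakes} when the algorithm submits a right query that causes $u$ or $\pi(u)$ to be exposed. Before answering that query, it computes $\Pi$ and the ratios $L_i=L(e_i\delta_u^\top)$ from the products answered so far. It then draws $I$ with probability proportional to $L_I$, and from then on it answers using
\[
\mG+(\mathrm{Id}-\Pi)(e_I\delta_u^\top).
\]

\begin{lemma}[Late planting]
\label{lem:lazy}
Fix $\pi$ and lists satisfying Lemma~\ref{lem:mask}. For an algorithm with at most $Q'$ left products, making all blocks lazy changes the distribution of the output by $o(1)$ in total variation.
\end{lemma}
\begin{proof}
A left product is a sum of one left product for each block and a known term. We may let the algorithm see all the summands. Now make the blocks lazy one at a time, treating the other blocks, which are independent, as part of the procedure.

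Until the block wakes, Lemma~\ref{lem:mask} supplies the hypothesis of Lemma~\ref{lem:invisible}. So the real and lazy transcripts up to that moment are within $O(n_0^{-1/16})$ of each other. Condition on a common such transcript. In the real block, Bayes' rule shows that the planted index has law proportional to $L_I$, as in the lazy block. Given this index as well, \eqref{eq:post} shows that the two blocks answer all later queries from identically distributed matrices. The total error over the $d^6$ blocks is $O(d^6n_0^{-1/16})=o(1)$.
\end{proof}

\subsection{Following the cycle}

Lazy blocks reduce the problem to the following game. In each round a player adds coordinates to a set $\mathcal E$, whose size may never exceed $d/50$. The player is then told all edges of $\pi$ with an endpoint in $\mathcal E$.

\begin{lemma}[Cycle game]
\label{lem:game}
After $q$ rounds, the longest directed path of revealed edges starting at vertex $1$ has expected length at most $5q$.
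\end{lemma}
\begin{proof}
Before any round, the revealed edges partition $[d]$ into $m\ge d-2d/50$ directed paths, some of them single vertices. Call these \emph{fragments}. No endpoint of a fragment lies in $\mathcal E$. So, given the history, the cyclic order of the fragments is uniform.

Call a fragment \emph{touched} if it contains a coordinate added in this round. At most $d/50$ fragments are touched. Let $F_0$ be the fragment containing vertex $1$, and let $F_1,F_2,\dots$ follow it on the cycle. The edge between two consecutive fragments is revealed only if one of them is touched. So the path from $1$ reaches $F_j$ only if each of the $s=\lfloor(j-1)/2\rfloor$ pairs $(F_1,F_2),(F_3,F_4),\dots$ preceding $F_j$ contains a touched fragment.

A given fragment $F\ne F_0$ equals $F_j$ with probability $1/(m-1)$. Conditioned on this, a union bound over one choice from each pair shows that all $s$ pairs contain a touched fragment with probability at most
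\[
2^s\Bigl(\frac{d/50}{m-2}\Bigr)^s\le2^{-s}.
\]
The expected growth of the path in this round is therefore at most
\[
\sum_{F\ne F_0}\frac{|F|}{m-1}\sum_{j\ge1}2^{-\lfloor(j-1)/2\rfloor}\le\frac{4d}{m-1}\le5.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
By Lemma~\ref{lem:path}, it suffices to bound the probability that the output $x$ has the property stated there. That property depends only on $x$ and $\pi$. By Lemmas~\ref{lem:mask} and~\ref{lem:lazy}, we may assume that all blocks are lazy, at a cost of $o(1)$ in probability.

A player of the cycle game can simulate the lazy experiment. The player draws all the noise. At each right product it enlarges its set to $\mathcal E(X)$, where $X$ includes the new query. It then learns exactly the edges whose blocks wake, and blocks that are still asleep make no use of $\pi$. By Lemma~\ref{lem:few} the set has size at most $d/100$. In one last round the player adds $\{j:x_j\ge1/4\}$, provided that this set has size at most $d/100$.

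If $x$ has the property in Lemma~\ref{lem:path}, the revealed path from $1$ now has length at least $T/(32\alpha)$. The game has lasted $Q+1$ rounds. By Lemma~\ref{lem:game} and Markov's inequality, this happens with probability at most $160\alpha(Q+1)/T$.
\end{proof}

\appendix

\section{Additional Proofs}
\label{sec:app}

\begin{proof}[Proof of Lemma~\ref{lem:sim}]
(a) Apply Fact~\ref{fact:spectral} to $\mD^{1/2}\mA$ with $c=1/4$. Starting from $x=0$, repeat the step $x\gets x+\widetilde\mH^{-1}(z-\mH x)$. Each step uses two products. The eigenvalues of $\widetilde\mH^{-1}\mH$ lie in $[4/5,4/3]$, so each step divides the error in the $\mH$-norm by at least $3$.

(b) The algorithm of \cite{CCLY19}, in the form given in \cite[Lemma 2.5]{JLS22} with $p=\infty$, finds $w>0$ with $\|w\|_1\le2d$ and $a_i^\top(\mA^\top\mW\mA)^{-1}a_i\le1$ for all $i$, where $\mW=\mathrm{diag}(w)$. It needs $O(\log n)$ rounds of leverage score estimates of constant accuracy. Facts~\ref{fact:spectral} and~\ref{fact:jl} provide these. One more use of Fact~\ref{fact:spectral} gives $\mH_0$ with $\mA^\top\mW\mA\preceq\mH_0\preceq2\mA^\top\mW\mA$, and this matrix has both properties.

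(c) Apply Fact~\ref{fact:spectral} with $c=1/3$ to the matrix $[\mA\ \ b]$, and minimize the resulting quadratic form over vectors $(x,-1)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:exp}]
Condition on the $(t+1)$-st largest value $\tau$ and on the set of the $t$ indices with larger values. These $t$ values are then independent, and by memorylessness each exceeds $\tau+4$ with probability at least $e^{-4}$. If more than $t$ values lie within $4$ of the largest, then none of them exceeds $\tau+4$.
\end{proof}

\end{document}
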